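\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{mthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\s}{\sigma}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mod}{\operatorname{Mod}}

\begin{document}

\title{Counting finite-index subgroups of braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the subgroup growth of the braid group $B_n$ for every
$n\ge 2000$. The number of subgroups of index at most $k$ is
$(k!)^{\gamma+o(1)}$, where $1/\gamma=n(n-1)(n-2)$. When $\binom n3$
divides $k$, almost every subgroup of index $k$ is pulled back from the
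modular group by forgetting all but three strands, and this gives an
asymptotic formula for the number of such subgroups. We also find the
sharp upper bound for the first Betti number of a finite-index subgroup
of $B_n$, and the subgroup growth of the spherical and hyperelliptic
mapping class groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Subgroup growth}
A finitely generated group $G$ has finitely many subgroups of each index
$k$. Their number $a_k(G)$ is a basic measure of how rich $G$ is in finite
quotients, see \cite{LS}. The fastest possible growth is by a power of
$k!$. In that range, asymptotic formulas are known for free groups
\cite{Ha}, free products of finite groups \cite{Ne,Mu}, surface groups
\cite{MP}, Fuchsian groups \cite{LSh}, and torus knot groups \cite{BP}.
For right-angled Artin groups, the power of $k!$ was found in \cite{BPR}.

The example that matters here is the modular group $\G=\PSL(2,\Z)$, for
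which Newman \cite{Ne} proved that
\begin{equation}\label{eq:newman}
a_l(\G)\sim \big(12\pi\sqrt{e}\,\big)^{-1/2}\; l^{1/2}\,(l/e)^{l/6}\,
\exp\big(l^{1/2}+l^{1/3}\big).
\end{equation}

\subsection{Braid groups}
Work on the finite-index subgroups of the braid group $B_n$ has
concentrated on small indices, starting with Artin \cite{Ar} and Lin
\cite{Lin}. Matei and Suciu \cite{MS} combined these results with counts
of solvable quotients and machine computation, and tabulated $a_k(B_n)$
for $n\le 8$ and $k\le 16$. They raised the problem of describing the
sequence $a_k(B_n)$ for large $n$, and conjectured that it is governed by
whether $n$ divides $k$. As observed in \cite{FNST}, the conjecture as
stated fails at $k=\binom n2$.

For fixed $n$ and $k\to\infty$, the one case that has been understood is
the trefoil group $B_3$, where $a_k(B_3)\sim a_k(\G)$, see \cite{BP}. To
our knowledge, not even the power of $k!$ was known for any $n\ge 4$. In
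this paper we solve the problem for all large $n$. Divisibility does turn
out to be decisive, but the relevant divisor is $\binom n3$.

\subsection{An asymptotic formula}
Let $J$ be a subset of $[n]=\{1,\dots,n\}$, and let $G_J\le B_n$ consist
of the braids whose permutation preserves $J$. Deleting the strands in $J$
defines an epimorphism $G_J\to B_{n-\abs J}$, with kernel $K_J$. When
$\abs J=n-3$, we can go on to divide $B_3$ by its center, and obtain
\[
\varphi_J\colon G_J\longrightarrow B_3\longrightarrow \G .
\]
Call a subgroup of $B_n$ \emph{modular} if it equals $\varphi_J^{-1}(L)$
for some such $J$ and some finite-index subgroup $L\le\G$. Throughout,
constants implied by $O(\cdot)$ depend only on $n$.

\begin{mthm}\label{thm:growth}
Let $n\ge 2000$ and $N=\binom n3$. At most
$\exp\big(\frac{1}{12N}k\log k+O(k)\big)$ subgroups of index $k$ in $B_n$
fail to be modular, and
\begin{equation}\label{eq:main}
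a_{Nl}(B_n)\sim N\, a_l(\G)\qquad\text{as } l\to\infty .
\end{equation}
If $N$ does not divide $k$, then
$\log a_k(B_n)\le 4\binom n4^{-1}k\log k+O(k)$. In particular,
\[
\log\sum_{j\le k}a_j(B_n)\sim \frac{k\log k}{n(n-1)(n-2)} .
\]
\end{mthm}

Together with \eqref{eq:newman}, formula \eqref{eq:main} is completely
explicit. It also describes the typical connected cover, of large degree
divisible by $N$, of the space of monic square-free polynomials of degree
$n$. To get one, choose three of the roots, form the elliptic curve
branched over these and $\infty$, and pull back a cover of the modular
orbifold.

\subsection{First Betti numbers}
The same constant controls the homology of all finite covers of that
space. Write $\G(2)$ for the kernel of the natural map $\G\to S_3$.

\begin{mthm}\label{thm:betti}
Let $n\ge 2000$. Every finite-index subgroup $H$ of $B_n$ satisfies
\[
b_1(H)\le \frac{[B_n:H]}{n(n-1)(n-2)}+6 .
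\]
Equality holds if and only if $H=\varphi_J^{-1}(L)$, for some $J$ of size
$n-3$ and some finite-index subgroup $L$ of $\G(2)$.
\end{mthm}

\subsection{Tame and wild subgroups}
Both results come from a dichotomy. Write $K'$ for the commutator subgroup
of a group $K$. Call a finite-index subgroup of $B_n$ \emph{tame} if it
contains $K_J'$ for some $J$ with $\abs J>\frac n2+1$, and \emph{wild}
otherwise. A tame subgroup comes from a braid group on fewer strands, up to
an abelian extension. Wild subgroups are plentiful, and we make no attempt
to classify them. The key step is to show that they contribute little.

\begin{mthm}\label{thm:wild}
Let $n\ge 50$, and set $\delta_n=3n\,e^{-n/50}$. Then:
\begin{enumerate}
\item $B_n$ has at most $\exp(\delta_n k\log k+O(k))$ wild subgroups of
index $k$.
\item Each wild subgroup of index $k$ can be generated by at most
$2\delta_nk$ elements.
\end{enumerate}
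\end{mthm}

The bound $n\ge2000$ above serves to make $\delta_n$ smaller than
$2n^{-4}$. We have not tried to optimize it.

\subsection{Mapping class groups}
Let $\Mod_{0,n}$ be the mapping class group of the sphere with $n$ marked
points, which may be permuted. Here four points take over the role of the
three strands.

\begin{mthm}\label{thm:mcg}
Let $n\ge 2000$ and $M=\binom n4$. Let $\Delta$ be either $\Mod_{0,n}$ or,
for $n$ even, the hyperelliptic mapping class group of genus $\frac n2-1$.
Then $a_{Ml}(\Delta)\sim M\,a_l(\G)$ as $l\to\infty$, and
$\log\sum_{j\le k}a_j(\Delta)\sim\frac1{6M}k\log k$.
\end{mthm}

\subsection{Method}
A permutation that commutes with a group $T$ is determined by its values at
one point of each $T$-orbit. So if a group is generated by a chain of
commuting elements with long orbits, its actions can be specified cheaply.
This principle goes back to Gaboriau's work on cost \cite{Ga}. It was
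applied to rank gradients in \cite{AGN}, and commuting generators also
drive the counts in \cite{BPR}. The difficulty for braid groups is that we
must count all actions, and the generators may have very short orbits.

We show that, on the cosets of a wild subgroup, the group generated by
$\s_1,\s_3,\s_5,\dots$ has exponentially few orbits, relative to the
number of cosets. To do so, we prove that the proportion of cosets on which
$\s_1,\dots,\s_{m-1}$ all agree decays exponentially with $m$. That
estimate combines an exact propagation lemma (Lemma \ref{lem:square}) with
a version of the random subproduct argument of Babai, Luks, and Seress
\cite{BLS}.

\section{Band generators and strand deletion}\label{sec:braids}

This section fixes notation and collects the facts about braids that we
need. General references are \cite{Bi} and \cite{FM}.

\subsection{Band generators}
We view $B_n$ as the mapping class group of a disk with marked points
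$1,\dots,n$, with standard generators $\s_1,\dots,\s_{n-1}$. For $m\le n$,
we identify $B_m$ with $\langle\s_1,\dots,\s_{m-1}\rangle$. An arc $\alpha$
joining two marked points and avoiding the others determines a half twist
$\s_\alpha$, and $g\s_\alpha g^{-1}=\s_{g(\alpha)}$.

For $i<j$, the band generator $\s_{ij}$ of \cite{BKL} is
\begin{equation}\label{eq:band}
\s_{ij}=(\s_{j-2}\cdots\s_i)^{-1}\s_{j-1}(\s_{j-2}\cdots\s_i)
=(\s_{j-1}\cdots\s_{i+1})\,\s_i\,(\s_{j-1}\cdots\s_{i+1})^{-1}.
\end{equation}
If the marked points lie in order on a circle, then $\s_{ij}$ is the half
twist along the chord from $i$ to $j$. The following facts are standard.
\begin{itemize}
\item[(B1)] Band generators along disjoint chords commute.
\item[(B2)] If $i<j<l$, then any two of $\s_{ij},\s_{jl},\s_{il}$ generate
a subgroup containing the third.
\item[(B3)] Given $i_1<\dots<i_m$, some $g\in B_n$ satisfies
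$g\s_{pq}g^{-1}=\s_{i_pi_q}$ for all $1\le p<q\le m$.
\end{itemize}

Fix $m$ with $2\le m\le n$. Put $\tau=\s_{m-1}$, and $t_c=\s_{mc}^2$ for
$m<c\le n$. For a subset $I=\{c_1<\dots<c_l\}$ of $\{m+1,\dots,n\}$, put
$t_I=t_{c_1}\cdots t_{c_l}$. Write $I<I'$ if every element of $I$ is less
than every element of $I'$. In that case $t_{I\cup I'}=t_It_{I'}$.

\begin{lemma}\label{lem:rel}
Let $I,I'\subseteq\{m+1,\dots,n\}$.
\begin{enumerate}
\item $t_I$ commutes with $\s_1,\dots,\s_{m-2}$.
\item If $I<I'$, then $t_I$ commutes with $\tau^{-1}t_{I'}\tau$.
\item If $I\subseteq I'$, then $t_I$ commutes with $\tau t_{I'}\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:band}, we have $\tau^{-1}t_d\tau=\s_{m-1,d}^2$. Parts (1) and
(2) thus follow from (B1).

For (3), apply (B3) to the set $\{m-1,m\}\cup I'$. This reduces us to the
case $m=2$ and $I'=\{3,\dots,l\}$. Induction on $l$, using the first
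expression in \eqref{eq:band}, gives
$t_3\cdots t_l=\s_2\cdots\s_{l-2}\s_{l-1}^2\s_{l-2}\cdots\s_2$. Hence
$\tau t_{I'}\tau=\s_1\cdots\s_{l-1}^2\cdots\s_1$. This braid takes the
first strand once around the next $l-1$ strands. It therefore commutes with
$\s_2,\dots,\s_{l-1}$, and so with $t_I$.
\end{proof}

\subsection{Deleting strands}
The groups $G_J$ and $K_J$ were defined in the introduction. Clearly
$gK_Jg^{-1}=K_{gJ}$, and $K_J\le K_{\tilde J}$ when $J\subseteq\tilde J$.
For $J=[m]$, write $G_m$ and $K_m$. Then
\begin{equation}\label{eq:split}
G_m=K_m\rtimes\langle\s_{m+1},\dots,\s_{n-1}\rangle,\qquad
K_m=\langle B_m,\ t_{m+1},\dots,t_n\rangle .
\end{equation}
Indeed, by Artin's combing, the pure braids in $K_m$ are generated by the
elements $\s_{ij}^2$ with $i\le m$. Each of these lies in $B_m$, or is
conjugate under $B_m$ to some $t_c$.

\begin{lemma}\label{lem:K}
Let $\abs J=m\ge5$, and $s=n-m$.
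\begin{enumerate}
\item $G_J$ has index $\binom ns$ in $B_n$, and is generated by five
elements.
\item The half twists along arcs with both ends in $J$ lie in $K_J$, and
are conjugate to one another in $K_J$.
\item $K_J/K_J'\cong\Z\oplus\Z^s$. The group $G_J/K_J\cong B_s$ acts
trivially on $\Z$, and permutes the coordinates of $\Z^s$.
\item $K_J'$ is perfect.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $J=[m]$.

(1) By \eqref{eq:band} and \eqref{eq:split}, the group $G_m$ is generated
by $\s_m^2$ (if $s>0$) and two braid groups. Each braid group is generated
by two elements.

(2) These half twists are all conjugate to $\s_1$ in $G_m$, and the
complement to $K_m$ in \eqref{eq:split} centralizes $\s_1$.

(3) The abelianization is generated by $\s_1$ and the $t_c$. The exponent
sum of the braid formed by the strands in $J$, together with the total
linking number of these strands with each remaining strand, gives an
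equivariant isomorphism onto $\Z\oplus\Z^s$.

(4) Gorin and Lin \cite{GL} proved that $B_m'$ is perfect for $m\ge5$. So
$\s_1,\dots,\s_{m-1}$ have a common image in $K_m/K_m''$. This image is
central, since $\s_1$ commutes with every $t_c$. By Lemma
\ref{lem:rel}(2), the images of the $t_c$ then commute. Hence $K_m/K_m''$
is abelian.
\end{proof}

\section{Points at which the generators agree}\label{sec:agree}

In this section, $\Omega$ is a finite set on which $B_n$ acts, and
$5\le m\le n$. We keep the notation $\tau$, $t_c$, $t_I$, and put
$\rho=\s_1$. Our aim is to compare the sizes of $F_m$ and $F_{m-1}$, where
\[
F_m=\{x\in\Omega\mid \s_1x=\s_2x=\dots=\s_{m-1}x\}.
\]
We also need the set $E_m$ of points fixed by $K_m'$.

\subsection{Completing a square}

\begin{lemma}\label{lem:F}
The set $F_m$ is invariant under $B_m$. Moreover,
$F_{m-1}\cap\tau^aF_{m-1}\subseteq F_m$ for $a=\pm1$.
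\end{lemma}

\begin{proof}
Let $x\in F_m$ and $y=\rho x$. If $i,j<m$ and $\abs{i-j}\ge2$, then
$\s_iy=\s_i\s_jx=\s_j\s_ix=\s_jy$. Since $m\ge5$, such pairs connect all of
$1,\dots,m-1$. So $y\in F_m$. As $\Omega$ is finite, the first claim
follows.

Now let $y\in F_{m-1}\cap\tau^aF_{m-1}$, and put $\s=\s_{m-2}$. Note that
$\rho$ commutes with $\s$ and $\tau$. From $y\in F_{m-1}$ we get
$\s^ay=\rho^ay$. From $\tau^{-a}y\in F_{m-1}$ we get
$\tau^a\s\tau^{-a}y=\rho y$. By the braid relation,
$\tau^a\s\tau^{-a}=\s^{-a}\tau\s^a$. Hence $\tau\s^ay=\rho\s^ay$, that is,
$\rho^a\tau y=\rho^{a+1}y$. Thus $\tau y=\rho y$, and $y\in F_m$.
\end{proof}

\begin{lemma}\label{lem:square}
Let $u,v\in B_n$ commute with $\s_1,\dots,\s_{m-2}$. Suppose that $u$
commutes with $\tau^av\tau^b$, for some $a,b\in\{\pm1\}$. If $x$, $ux$, and
$vx$ all lie in $F_m$, then $uvx=vux\in F_m$.
\end{lemma}

\begin{proof}
The element $\rho$ commutes with $u$, $v$, and $\tau$. It preserves $F_m$,
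and agrees with $\tau$ there. Both $u$ and $v$ preserve $F_{m-1}$.

Put $w=\tau^av\tau^b$. For $y\in F_m$ we have $wy=\rho^b\tau^avy$. Taking
$y=x$ and using $vx\in F_m$ gives $wx=\rho^{a+b}vx$. Taking $y=ux$ gives
$wux=\rho^b\tau^avux$. Since $uw=wu$, we obtain
\[
\rho^a\,uvx=\tau^a\,vux .
\]
The left side is $u(\rho^avx)$, which lies in $uF_m\subseteq F_{m-1}$. The
right side lies in $\tau^avF_m\subseteq\tau^aF_{m-1}$. By Lemma
\ref{lem:F}, this point belongs to $F_m$. Applying $\rho^{-a}$ and
$\tau^{-a}$, which agree on $F_m$, completes the proof.
\end{proof}

As a first consequence, membership in $E_m$ can be tested on finitely many
neighbors of a point.

\begin{lemma}\label{lem:E}
$E_m=\{x\in F_m\mid t_cx\in F_m\text{ for all }c>m\}$.
\end{lemma}

\begin{proof}
Denote the right side by $\Phi$. The set $E_m$ is $K_m$-invariant, and it
lies in $F_m$ by Lemma \ref{lem:K}(2). So $E_m\subseteq\Phi$.

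Conversely, let $x\in\Phi$. By Lemmas \ref{lem:rel} and \ref{lem:square},
we have $t_ct_dx=t_dt_cx\in F_m$ for all $c\le d$. So each $t_d$ preserves
$\Phi$, and the $t_d$ commute on $\Phi$. The generators
$\s_1,\dots,\s_{m-1}$ act on $\Phi$ as $\rho$, which commutes with every
$t_c$ and preserves $\Phi$. By \eqref{eq:split}, the group $K_m$ acts on
$\Phi$ through an abelian group. Thus $\Phi\subseteq E_m$.
\end{proof}

\subsection{A recursive inequality}

\begin{proposition}\label{prop:rec}
$3\abs{F_m}\le 2\abs{F_{m-1}}+\abs{E_m}$.
\end{proposition}

\begin{proof}
Fix $x\in F_m\setminus E_m$, and call a set $I\subseteq\{m+1,\dots,n\}$
\emph{good} if $t_Ix\in F_m$. Suppose $I$ is good. Repeated use of Lemma
\ref{lem:square}, with $u=v=t_I$, shows that $t_I^jx\in F_m$ for all
$j\ge0$. Since $\Omega$ is finite, $t_I^{-1}x\in F_m$ as well.

We claim that if $I<I'$, and two of the three sets $I$, $I'$, $I\cup I'$
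are good, then so is the third. Indeed, apply Lemma \ref{lem:square} with
$(u,v)$ equal to
\[
(t_I,\ t_{I'}),\qquad (t_I^{-1},\ t_{I\cup I'}),\qquad\text{or}\qquad
(t_{I'}^{-1},\ t_{I\cup I'}),
\]
according to which two sets are known to be good. The required commutation
is Lemma \ref{lem:rel}(2) in the first case, and Lemma \ref{lem:rel}(3) in
the other two.

By Lemma \ref{lem:E}, some singleton $\{c\}$ is not good. Choose $c$
minimal. Let $I$ be a set not containing $c$, and write $I=I_1\cup I_2$
with $I_1<\{c\}<I_2$. By the claim and the minimality of $c$, the set $I_1$
is good. If $I$ and $I\cup\{c\}$ were both good, the claim would show that
$I_2$ and $\{c\}\cup I_2$ are good, and then that $\{c\}$ is good. So at
most half of all the sets $I$ are good for $x$.

Averaging over $x$, we find a single $I$ such that $t_I$ moves at least
half of the points of $F_m\setminus E_m$ out of $F_m$. These points land in
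$F_{m-1}\setminus F_m$, since $t_I$ preserves $F_{m-1}$. Therefore
$\abs{F_m}-\abs{E_m}\le2(\abs{F_{m-1}}-\abs{F_m})$.
\end{proof}

\section{Tame and wild subgroups}\label{sec:idle}

From now on, $n\ge50$. We describe the tame subgroups, and then apply
Proposition \ref{prop:rec} to the wild ones.

\subsection{Idle strands}
Let $\Omega$ be a finite $B_n$-set. Say that a set $J\subseteq[n]$, with
$\abs J\ge5$, is \emph{idle} at $x\in\Omega$ if $K_J'$ fixes $x$. In that
case $J$ is idle at every point of $K_Jx$, and each subset of $J$ with at
least five elements is idle at $x$.

\begin{lemma}\label{lem:idle}
A set $J$, with $\abs J\ge5$, is idle at $x$ if and only if all half twists
along arcs with both ends in $J$ send $x$ to the same point.
\end{lemma}

\begin{proof}
Necessity follows from Lemma \ref{lem:K}(2). For sufficiency, we may assume
$J=[m]$. If $g\in K_m$ and $i<m$, then $g^{-1}\s_ig$ is a half twist with
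both ends in $J$. So $\s_igx=g(g^{-1}\s_ig)x$ does not depend on $i$. Thus
$K_mx\subseteq F_m$, and $x\in E_m$ by Lemma \ref{lem:E}.
\end{proof}

\begin{lemma}\label{lem:union}
If $J_1$ and $J_2$ are idle at $x$, and $\abs{J_1\cap J_2}\ge2$, then
$J_1\cup J_2$ is idle at $x$.
\end{lemma}

\begin{proof}
Choose an arc $\eta$ with both ends in $J_1\cap J_2$, and put
$z=\s_\eta x$. Every half twist with both ends in $J_1$, or both ends in
$J_2$, sends $x$ to $z$. Since $\s_\eta\in K_{J_1}\cap K_{J_2}$, the sets
$J_1$ and $J_2$ are idle at $z$ as well.

Let $\alpha$ be an arc from $p\in J_1\setminus J_2$ to
$q\in J_2\setminus J_1$. Choose an arc $\beta$ from $p$ to a point of
$J_1\cap J_2$. Then $\gamma=\s_\beta(\alpha)$ has both ends in $J_2$, and
so $\s_\gamma z=\s_\eta z=\s_\beta z$. It follows that
\[
\s_\alpha x=\s_\beta^{-1}\s_\gamma\s_\beta x=\s_\beta^{-1}\s_\gamma z=z .
\]
Now apply Lemma \ref{lem:idle}.
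\end{proof}

\begin{corollary}\label{cor:core}
If $H\le B_n$ is tame, then among the sets $J$ with $\abs J>\frac n2+1$ and
$K_J'\le H$ there is a largest one. For this set,
$K_J'\le H\le G_J$.
\end{corollary}

\begin{proof}
Any two such sets share more than two points, so Lemma \ref{lem:union},
applied to $B_n/H$, shows that their union is another. If $J$ is the
largest one and $h\in H$, then $K_{hJ}'=hK_J'h^{-1}\le H$. Hence $hJ=J$.
\end{proof}

We call $s=n-\abs J$ the \emph{core size} of $H$. Note that $s<n/2$.

\subsection{Exponential decay}

\begin{proposition}\label{prop:decay}
Let $H\le B_n$ be a wild subgroup of index $k$, and $\Omega=B_n/H$. Then
$\abs{F_m}\le7\,(2/3)^m\,k$ for $5\le m\le n$.
\end{proposition}

\begin{proof}
Conjugates of $H$ are wild, so every set which is idle at some point has at
most $q=\lfloor\frac n2+1\rfloor$ elements. Fix $x\in\Omega$. By Lemma
\ref{lem:union}, a given pair of strands lies in at most one maximal idle
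set at $x$, and therefore in at most $\binom{q-2}{m-2}$ idle sets of size
$m$. The same pair lies in $\binom{n-2}{m-2}$ sets of size $m$ altogether.
So the proportion of $m$-element sets that are idle at $x$ is at most
\[
\binom{q-2}{m-2}\Big/\binom{n-2}{m-2}
\le\Big(\frac{q-2}{n-2}\Big)^{m-2}\le2^{2-m}.
\]
Each $m$-element set is idle at exactly $\abs{E_m}$ points. Averaging over
$x$ gives $\abs{E_m}\le2^{2-m}k$.

Put $f_m=\abs{F_m}/k+2^{2-m}$. By Proposition \ref{prop:rec},
\[
3f_m\le2\abs{F_{m-1}}/k+4\cdot2^{2-m}=2f_{m-1}\qquad(m\ge5).
\]
Since $f_4\le5/4$, we get $f_m\le\frac54(2/3)^{m-4}\le7(2/3)^m$.
\end{proof}

\section{Counting wild subgroups}\label{sec:wild}

In this section we prove Theorem \ref{thm:wild}.

\subsection{Orbits of commuting half twists}
We first show that if one generator has many fixed points, then so does a
large braid subgroup.

\begin{lemma}\label{lem:fix}
Let $Z$ be a finite, non-empty $B_\nu$-set in which $\s_1$ moves a
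proportion $\epsilon\le\frac12$ of the points. If $2\le m\le\nu$ and
$2m\le\nu+3$, then $B_m$ fixes at least $(1-2\epsilon)^{m-1}\abs Z$ points.
\end{lemma}

\begin{proof}
For $z\in Z$, declare $i<j$ in $[\nu]$ to be equivalent if $\s_{ij}z=z$. By
(B2), this defines an equivalence relation. Let $y(z)$ be the proportion of
$\{2,\dots,\nu\}$ that is equivalent to $1$. All band generators are
conjugate to $\s_1$, so the mean of $y$ is $1-\epsilon$.

Let $p$ be the proportion of $Z$ fixed by $B_m$. By (B3), each $m$-element
subset of $[\nu]$ lies in a single class for exactly $p\abs Z$ points $z$.
So $p$ is the probability that, for a random $z$, all of $m-1$ elements
drawn without replacement from $\{2,\dots,\nu\}$ are equivalent to $1$.

Fix $z$ with $y(z)>\frac12$. After $i\le m-2\le(\nu-1)/2$ successful draws,
the next one succeeds with probability
\[
1-(1-y(z))\frac{\nu-1}{\nu-1-i}\ge2y(z)-1 .
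\]
Hence $p$ is at least the mean of $\max(0,2y-1)^{m-1}$. By convexity, this
mean is at least $(1-2\epsilon)^{m-1}$.
\end{proof}

\begin{proposition}\label{prop:orbits}
Let $H\le B_n$ be a wild subgroup of index $k$, and let
$r=\lceil0.39\,n\rceil$. The group generated by half twists along $r$
disjoint arcs has at most $6e^{-n/50}k$ orbits on $\Omega=B_n/H$.
\end{proposition}

\begin{proof}
For $0\le j\le r$, let
$T_j=\langle\s_{n-1},\s_{n-3},\dots,\s_{n-2j+1}\rangle$, and let $Z_j$ be
the set of $T_j$-orbits in $\Omega$. The group in the statement is
conjugate to $T_r$, so we must bound $\abs{Z_r}$.

For $j<r$, the group $B_{n-2j}$ commutes with $T_j$, and so acts on $Z_j$.
Let $\epsilon_j$ be the proportion of $Z_j$ moved by $\s_1$, or
equivalently by $\s_{n-2j-1}$. The elements of $Z_{j+1}$ correspond to the
cycles of $\s_{n-2j-1}$ on $Z_j$, whence
\[
\abs{Z_{j+1}}\le(1-\epsilon_j/2)\abs{Z_j}.
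\]
If $\epsilon_j>1/10$ for all $j<r$, then
$\abs{Z_r}\le(19/20)^rk\le e^{-n/50}k$, because $0.39\log(20/19)>1/50$.

Suppose instead that $\epsilon_j\le1/10$ for some $j<r$. Put $\nu=n-2j$ and
$m=\lceil0.11\,n\rceil$. Then $\nu>0.22\,n$, so $5\le m\le\nu$ and
$2m\le\nu+3$. By Lemma \ref{lem:fix}, the group $B_m$ preserves at least
$(4/5)^{m-1}\abs{Z_j}$ of the $T_j$-orbits.

On such an orbit, $B_m$ centralizes a transitive abelian permutation group.
A transitive abelian group is its own centralizer, so $B_m$ acts there
through an abelian group. The conjugate elements $\s_1,\dots,\s_{m-1}$
therefore agree on the orbit, that is, the orbit lies in $F_m$. Proposition
\ref{prop:decay} now gives
\[
\abs{Z_r}\le\abs{Z_j}\le(5/4)^{m-1}\abs{F_m}\le6\,(5/6)^mk\le6e^{-n/50}k,
\]
because $0.11\log(6/5)>1/50$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:wild}}
Let $T\cong\Z^d$ be generated by the $d=\lfloor n/2\rfloor$ generators
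$\s_i$ with $i$ odd. If $i$ is even, then $\s_i$ commutes with at least
$d-2\ge r$ of them. Let $T^{(i)}$ be the subgroup that these generate. Put
$\omega=6e^{-n/50}k$. By Proposition \ref{prop:orbits}, each $T^{(i)}$ has
at most $\omega$ orbits on the cosets of a wild subgroup of index $k$.
Hence so does $T$.

(1) Each wild subgroup of index $k$ is the stabilizer of $1$ in exactly
$(k-1)!$ transitive actions of $B_n$ on $[k]$. To specify such an action,
first choose its restriction to $T$. Hall's formula \cite{Ha}, \cite{LS}
reads
\[
\sum_{k\ge0}\frac{\abs{\Hom(\Z^d,S_k)}}{k!}\,x^k
=\exp\Big(\sum_{l\ge1}\frac{a_l(\Z^d)}{l}\,x^l\Big).
\]
Since $a_l(\Z^d)$ grows polynomially, this series converges at $x=1/2$. So
there are $O(2^kk!)$ choices for the restriction.

For $i$ even, the permutation $\s_i$ is then determined by its values at
one point of each $T^{(i)}$-orbit. This leaves at most $k^\omega$ choices,
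and there are at most $n/2$ even indices. The number of wild subgroups of
index $k$ is thus $O(k\,2^kk^{n\omega/2})$, and $n\omega/2=\delta_nk$.

(2) Consider the groupoid whose objects are the points $x$ of
$\Omega=B_n/H$, with an arrow $(g,x)$ from $x$ to $gx$ for each $g\in B_n$.
It is connected, and its vertex groups are isomorphic to $H$.

Let $\omega_0\ge1$ be the number of $T$-orbits. Subgroups of $T$ are
generated by $d$ elements. So the arrows $(t,x)$ with $t\in T$ are
generated by a spanning tree and $d$ loops in each orbit, which makes
$k-\omega_0+d\omega_0$ arrows in all. For $i$ even and $t\in T^{(i)}$, we
have
\[
(\s_i,tx)=(t,\s_ix)\circ(\s_i,x)\circ(t,x)^{-1}.
\]
So it is enough to add one arrow $(\s_i,x)$ for each $T^{(i)}$-orbit.

The groupoid is therefore generated by at most $k-1+(n-1)\omega$ arrows.
Contracting a spanning tree of $k-1$ of them, we see that $H$ is generated
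by at most $(n-1)\omega\le2\delta_nk$ elements. \qed

\section{Counting tame subgroups}\label{sec:tame}

We now assume $n\ge2000$, and put $N=\binom n3$ and $M=\binom n4$. The
function $n^5e^{-n/50}$ is decreasing in this range, and
$\frac32\cdot2000^5<e^{40}$. This gives the first of the elementary
inequalities
\begin{equation}\label{eq:ineq}
\delta_n<\frac2{n^4}<\frac1{12M},\qquad
4\binom n5^{-1}<\frac1{12M},\qquad \frac4M<\frac1{12N}.
\end{equation}

\subsection{Extensions of the modular group}
Polycyclic groups have polynomial subgroup growth \cite{LS}. By
\eqref{eq:newman}, we have $\log a_l(\G)=\frac16l\log l+O(l)$. The next
lemma is a standard consequence of these two facts.

\begin{lemma}\label{lem:ext}
Let $Q$ be a finitely generated group, with a polycyclic normal subgroup
$A$ such that $Q/A\cong\G$. There is a constant $C$ such that at most
$C^l\,l^{l/12}$ subgroups of index $l$ in $Q$ do not contain $A$.
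\end{lemma}

\begin{proof}
Suppose $Q$ is generated by $g$ elements. Let $H$ be such a subgroup, and
put $D=H\cap A$ and $d=[A:D]\ge2$. There are $a_{l/d}(\G)$ choices for
$HA$, and polynomially many for $D$.

Given these, fix at most $gl/d$ generators $y_i$ for $HA$. For each $i$,
there is an $a_i\in A$ with $y_ia_i\in H$. Then $H$ is generated by $D$ and
the elements $y_ia_i$, so it is determined by the cosets $a_iD$. This
leaves at most $d^{gl/d}\le2^{gl}$ choices. Now sum over the divisors
$d\ge2$ of $l$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:growth}}\label{subsec:proof1}
We sort the tame subgroups $H$ of index $k$ by their core size $s$. Recall
from Corollary \ref{cor:core} that $K_J'\le H\le G_J$, with $\abs J=n-s$.
In particular, $\binom ns$ divides $k$. The number of choices for $J$
depends only on $n$.

\emph{Core size $s\le2$.} The group $G_J/K_J'$ is polycyclic, by Lemma
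\ref{lem:K}(3). So the number of these subgroups is polynomial in $k$.

\emph{Core size $s=3$.} Let $Q=G_J/K_J'$ and $A=\ker(\varphi_J)/K_J'$. Then
$A$ is an extension of $\Z$ by $\Z^4$, and $Q/A\cong\G$. If $H$ is not
modular, then $H/K_J'$ does not contain $A$. By Lemma \ref{lem:ext}, with
$l=k/N$, there are at most $\exp(\frac1{12N}k\log k+O(k))$ such subgroups.

\emph{Core size $s\ge4$.} A group with five generators has at most
$l\,(l!)^4$ subgroups of index $l$. By Lemma \ref{lem:K}(1), the number of
these subgroups is at most
\begin{equation}\label{eq:bigcore}
\exp\Big(4\tbinom ns^{-1}k\log k+O(k)\Big).
\end{equation}
Here $\binom ns\ge M$, since $4\le s<n/2$.

Adding the wild subgroups, by Theorem \ref{thm:wild}(1), and using
\eqref{eq:ineq}, we obtain the bound on non-modular subgroups. If
$N\nmid k$, there are no modular subgroups and no subgroups of core size
$3$, and we obtain the stated bound on $a_k(B_n)$.

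It remains to count the modular subgroups of index $Nl$. Each of the $N$
sets $J$ contributes $a_l(\G)$ of them. If $H$ arises from both $J$ and
$\tilde J$, then $K_J\le H\le G_{\tilde J}$. Since $K_J$ induces every
permutation of $J$, this forces $J=\tilde J$. So there are exactly
\[
N\,a_l(\G)=\exp\Big(\tfrac1{6N}k\log k+O(k)\Big)
\]
modular subgroups of index $k=Nl$, and they outnumber all the others.
Finally, $6N=n(n-1)(n-2)$. \qed

\medskip
The constant $\frac1{12N}$ in the theorem cannot be lowered. To see this,
intersect each $\varphi_J^{-1}(L)$ with the subgroup of braids that permute
$J$ evenly. The proof also shows that
$\log a_k(B_n)\le\delta_nk\log k+O(k)$ whenever $k$ is divisible by no
$\binom ns$ with $3\le s<n/2$, for instance when $k$ is prime.

\subsection{Proof of Theorem \ref{thm:mcg}}
We use the following facts from \cite{FM}. The group $\Delta$ is a quotient
of $B_n$, and it maps onto $\Mod_{0,n}$ with kernel of order at most $2$.
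Moreover, $\Mod_{0,3}\cong S_3$ and $\Mod_{0,4}\cong(\Z/2)^2\rtimes\G$.

Write bars for images in $\Delta$, and let $\abs J=n-s$ with $s\in\{3,4\}$.
Forgetting the points of $J$ gives an epimorphism
$\bar G_J\to\Mod_{0,s}$. By the Birman exact sequence, $\bar K_J$ has index
at most $2$ in its kernel. Hence $\bar G_J/\bar K_J'$ is polycyclic if
$s=3$. If $s=4$, this group maps onto $\G$ with polycyclic kernel.

Identify subgroups of $\Delta$ with their preimages in $B_n$, and repeat
the count of \S\ref{subsec:proof1}. Core sizes $s\le3$ contribute
polynomially many subgroups of index $k$. The wild subgroups, and those of
core size $s\ge5$, number at most $\exp(\frac1{12M}k\log k+O(k))$, by
Theorem \ref{thm:wild}, \eqref{eq:ineq}, and \eqref{eq:bigcore}. By Lemma
\ref{lem:ext}, the same bound holds for the subgroups of core size $4$ that
are not pulled back along one of the $M$ maps $\bar G_J\to\G$.

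As before, different sets $J$ give disjoint families of pullbacks. So there
are exactly $M\,a_l(\G)$ pullbacks of index $Ml$, and the theorem follows.
\qed

\section{First Betti numbers}\label{sec:betti}

In this section we prove Theorem \ref{thm:betti}. Let $H\le B_n$ have index
$k$. We must show that $b_1(H)\le k/(6N)+6$, and decide when equality
holds.

\subsection{Modular subgroups}
Let $L\le\G$ have index $l$. Then $L$ is a free product of a free group of
rank $b_1(L)$ and some finite cyclic groups, and its Euler characteristic
is $-l/6$. Hence
\begin{equation}\label{eq:L}
b_1(L)\le1+l/6,
\end{equation}
with equality if and only if $L$ is torsion-free.

Let $H=\varphi_J^{-1}(L)$, so that $k=Nl$. By \eqref{eq:split}, we have
$H\cong K_J\rtimes\tilde L$, where $\tilde L$ is the preimage of $L$ in
$B_3$. The exponent sum is non-zero on the center of $B_3$, so
$b_1(\tilde L)=b_1(L)+1$. Let $o(L)\le3$ be the number of orbits of $L$ on
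the three remaining strands. By Lemma \ref{lem:K}(3), the coinvariants of
$\tilde L$ on $K_J/K_J'$ have rank $1+o(L)$. Therefore
\[
b_1(H)=b_1(L)+2+o(L)\le k/(6N)+6 .
\]
Equality holds exactly when $L$ is torsion-free and $o(L)=3$. Since $\G(2)$
is torsion-free, this means that $L\le\G(2)$.

\subsection{The remaining subgroups}
Suppose $H$ is not modular. We show that the inequality is strict.

If $H$ is wild, then $b_1(H)\le2\delta_nk<k/(6N)$, by Theorem
\ref{thm:wild}(2) and \eqref{eq:ineq}.

If $H$ is tame, of core size $s\ge4$, then Lemma \ref{lem:K}(1) and
Schreier's formula give $b_1(H)\le4k/M+1<k/(6N)+1$.

Finally, let $H$ be tame, of core size $s\le3$. By Lemma \ref{lem:K}(4), we
have $b_1(H)=b_1(H/K_J')$. If $s\le2$, then $G_J/K_J'$ is polycyclic, of
Hirsch length at most $4$, and so $b_1(H)\le4$. If $s=3$, then $H$ does not
contain $\ker\varphi_J$, so $L=\varphi_J(H)$ has index at most $k/(2N)$ in
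$\G$. The kernel of $H/K_J'\to L$ is polycyclic, of Hirsch length $5$. By
\eqref{eq:L},
\[
b_1(H)\le b_1(L)+5\le k/(12N)+6 .
\]
This completes the proof of Theorem \ref{thm:betti}. \qed

\section{Braids on few strands}\label{sec:few}

Our method does not reach small values of $n$, and some restriction on $n$
is necessary. There is an epimorphism $B_4\to B_3$, sending both $\s_1$ and
$\s_3$ to $\s_1$. So forgetting all but four strands also leads to the
modular group, and gives at least $a_l(\G)$ subgroups of index
$\binom n4l$. For $n=4,5,6$ we have $\binom n4<\binom n3$, and
\eqref{eq:main} fails. For $n=7$ the two binomial coefficients are equal,
and the two families have the same size. We know of no obstruction beyond
these.

\begin{question}
Does formula \eqref{eq:main} hold for every $n\ge8$?
\end{question}

\end{document}
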